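\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Exponential ergodicity of attractive nearest neighbour spin systems with positive rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gray proved in 1982 that a spin system on the integers has a unique
invariant measure if its flip rates are nearest neighbour, periodic,
strictly positive and either attractive or repulsive. His theorem gives
no rate of convergence. We prove that, under the same assumptions, the
convergence is always exponential, uniformly in the initial
configuration. More precisely, the coalescence time of coupling from
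the past has an exponential tail. The conclusion persists under all
sufficiently small finite range perturbations of the rates, which need
be neither monotone nor periodic.
\end{abstract}

\section{Introduction}

The positive rates problem asks which one-dimensional particle systems
with strictly positive rates forget their initial state. G\'acs
\cite{Ga} showed that not all of them do. The basic affirmative result
is due to Gray \cite{Gr82} who, following work of Liggett \cite{Li78},
proved uniqueness of the invariant measure for attractive or repulsive
nearest neighbour spin systems. This leaves open whether the class
contains critical points, at which the equilibrium is unique but is
approached slowly. We show that it does not.

We consider Markov processes on $\{0,1\}^{\Z}$ in which the spin at $x$
flips at rate $c(x,\eta)$ when the configuration is $\eta$. The rates
have {\it range} $\ell$ if $c(x,\eta)$ depends only on the spins within
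distance $\ell$ of $x$. In the {\it nearest neighbour} case $\ell=1$ we
write
$$
c(x,\eta)=\begin{cases}
\lambda_x(\eta(x-1),\eta(x+1)), & \eta(x)=0,\\
\mu_x(\eta(x-1),\eta(x+1)), & \eta(x)=1.
\end{cases}
$$
Such rates are {\it attractive} if each $\lambda_x$ is nondecreasing
and each $\mu_x$ is nonincreasing, and {\it repulsive} if the opposite
monotonicities hold. They are {\it periodic} if, for some $p\geq1$,
$\lambda_{x+p}=\lambda_x$ and $\mu_{x+p}=\mu_x$ for all $x$. For
strictly positive periodic rates of either kind we prove that the
invariant measure $\nu$ satisfies, for some $C,\gamma>0$,
\begin{equation}\label{main}
\sup_\eta\left|P_\eta(\eta_t\in \Gamma)-\nu(\Gamma)\right|\leq C|F|e^{-\gamma t},
\qquad t\geq0,
\end{equation}
whenever the event $\Gamma$ depends only on the spins in the finite set
$F$.

To our knowledge no rate of convergence was known for the whole class.
Exponential bounds are available for weakly dependent rates
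(\cite{Li85}, Theorem I.4.1), for additive and cancellative systems
\cite{Gri}, and for attractive stochastic Ising models \cite{Ho1}, which
are reversible. Gray \cite{Gr86} obtained exponential convergence from
the all ones configuration for noncritical systems which are not
ergodic. Recent criteria rest on a Bernoulli invariant measure
\cite{MT} or on algebraic conditions on the rates \cite{GM1,GM2}.
Holley \cite{Ho2} (see also \cite{AH}) proved that, for attractive
systems on $\Z$, convergence faster than $1/t$ must be exponential.
Exponential convergence is the hypothesis of the stability theorem of
Crawford and De Roeck \cite{CDR}, and of B\'erard's construction
\cite{Be} of coupling from the past in discrete time.

The paper is organized as follows. In Section \ref{s2} we describe the
graphical construction, and we split the set of sites which still
remember the initial state into cells. In Section \ref{s3} we compare
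the minimum of two trajectories with the trajectory started from their
minimum. The use of half-line initial conditions, and of a local
modification where two edges meet, goes back to \cite{Gr82}; Gray's
theorem itself is not needed. The main step is in Section \ref{s4}: by
means of Harris' inequality we show that taking minima and maxima
almost commutes with the dynamics. In Section \ref{s5} we deduce that
the cells contain large holes, and then that the distance between
surviving cells grows faster than linearly. Finally, in Section
\ref{s6}, a finite size criterion of the kind used in \cite{Ho2,AH}
gives (\ref{main}), its stability, and a perfect simulation algorithm.

\section{Graphical construction, paths and cells}\label{s2}

Until Section \ref{s6} the rates are nearest neighbour, attractive, of
period $p$, and take values in $[\epsilon,\Lambda)$, with $\epsilon>0$.
An interval is a finite set of consecutive integers.

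Consider a Poisson process of {\it marks} $(x,t,\pm,u)$ on
$\Z\times\mathbf{R}\times\{+,-\}\times[0,\Lambda]$, with unit
intensity. At time $t$, a $+$ mark turns a $0$ at $x$ into a $1$, and a
$-$ mark turns a $1$ at $x$ into a $0$, provided that $u$ does not
exceed the current flip rate at $x$. Otherwise nothing happens. A mark
with $u\leq\epsilon$ is called {\it spontaneous}: it sets the spin
regardless of the configuration. Almost surely the marks have distinct
times. We write $\Phi_{s,t}$ for the resulting random map from time $s$
to time $t$, and $\mathcal{F}_t$ for the $\sigma$-algebra of the marks
up to time $t$. The {\it trajectory} of $\eta$ is
$\eta_t=\Phi_{0,t}\eta$. In particular $\zero_t$ and $\one_t$ are the
trajectories of the constant configurations.

The construction makes sense for any rates of range $\ell$ bounded by
$\Lambda$. The distance over which influence travels to a given side in
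time $t$, forward or backward, is stochastically at most $\ell$ times a
Poisson variable of mean $2\Lambda\ell t$. Hence there is an integer
$v=v(\Lambda,\ell)$ such that
\begin{equation}\label{cone}
P(\hbox{this distance exceeds } vt)\leq e^{-t},\qquad t\geq 0.
\end{equation}

By attractiveness every mark acts as a monotone map. Moreover, adding a
$+$ mark or deleting a $-$ mark raises all the trajectories. Call a
function of the marks {\it increasing} if these two operations cannot
decrease it. We use three standard facts.
\begin{itemize}
\item {\it Harris' inequality} (\cite{LP}, Theorem 20.4): bounded
increasing functions have nonnegative covariance.
\item {\it Mecke's formula} (\cite{LP}, Theorem 4.1): if $\omega$ is the
set of marks and $f\geq0$, then
$\mathbf{E}\sum_{e\in\omega}f(e,\omega)=\int \mathbf{E}f(e,\omega\cup\{e\})\,de$.
\item {\it Mass transport}: if $f\geq0$ and $f(k+p,z+p)=f(k,z)$, then
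\begin{equation}\label{mt}
\sum_{k=1}^p\sum_{z\in\Z}f(k,z)=\sum_{z=1}^p\sum_{k\in\Z}f(k,z).
\end{equation}
\end{itemize}

A {\it path} on $[s,t]$ is a right continuous function
$\pi:[s,t]\to\Z$ with finitely many jumps, all of size one. The jumps
may occur at any time. For $i\in\{0,1\}$, it is an {\it $i$-path} of a
trajectory if $\eta_r(\pi(r))=i$ for all $r\in[s,t]$. Thus the existence
of a $1$-path between two given sets is an increasing event.

\begin{lemma}\label{paths}
(a) Let $S_r$ be the set of sites at which the spins of finitely many
trajectories satisfy a given condition at time $r$. If $\pi(r)\in S_r$
and $\pi'(r)\notin S_r$ for all $r\in[s,t]$, then the paths $\pi$ and
$\pi'$ keep their order.

(b) If $\eta_t(z)<\eta'_t(z)$, there is a path on $[0,t]$ ending at $z$
along which $\eta<\eta'$.
\end{lemma}

\begin{proof}
(a) The paths never coincide, so they could change order only by
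exchanging two adjacent sites at the same instant. This requires two
simultaneous marks.

(b) If $\eta(x)<\eta'(x)$ just after a mark at $x$, then by
monotonicity $\eta<\eta'$ just before it at one of $x-1,x,x+1$.
Iterating backward, we reach time $0$ in finitely many steps.
\end{proof}

The set of sites which remember the initial state at time $t$ is
$$
D_t=\{z:\zero_t(z)<\one_t(z)\}.
$$
Let $L^k$ be the indicator of $[k,\infty)$. A spin at time $t$ depends
on finitely many initial spins, so each $z\in D_t$ has a {\it root}
$k(z)\in\Z$, such that $L^k_t(z)=1$ if and only if $k\leq k(z)$. The
{\it cell} of the interval $I=[a,b)$ is
$$
C_t(I)=\{z\in D_t:k(z)\in I\}=\{z:L^b_t(z)<L^a_t(z)\}.
$$
We set
$$
g_t(n)=\max_{|I|=n}P(C_t(I)\neq\emptyset).
$$
This is nonincreasing in $t$ and nondecreasing in $n$. It tends to $1$
as $n\to\infty$, since a site without marks is its own root.

\begin{lemma}\label{cells}
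The root $k(z)$ is a nondecreasing function of $z\in D_t$. Moreover
$g_t(n)\to0$ as $t\to\infty$, for each $n$.
\end{lemma}

\begin{proof}
Suppose that $k(z)<k(z')=k$. Then $L^k_t(z)<\one_t(z)$ and
$\zero_t(z')<L^k_t(z')$. By Lemma \ref{paths}(b), the trajectory of
$L^k$ has a $0$-path from $(-\infty,k)$ to $z$ and a $1$-path from
$[k,\infty)$ to $z'$. Hence $z<z'$ by Lemma \ref{paths}(a).

For the second claim it suffices to consider $C_t=C_t(\{k\})$. By
(\ref{mt}), $\mathbf{E}|C_t|\leq p$. Suppose that in $(t,t+1]$ each
site of $C_t$ has exactly one mark, a spontaneous one, while the other
neighbours of these sites have none. Then $C_{t+1}=\emptyset$. So for
each $j$ there is $c_j>0$ with
$$
c_jP(1\leq|C_t|\leq j)\leq P(C_t\neq\emptyset)-P(C_{t+1}\neq\emptyset).
$$
The right-hand side tends to $0$. Therefore
$\lim_tP(C_t\neq\emptyset)\leq p/j$ for every $j$.
\end{proof}

\section{Pairs of configurations which cross once}\label{s3}

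For two configurations $\alpha,\beta$ let
$$
A_t=\{x:\alpha_t(x)<\beta_t(x)\},\qquad B_t=\{x:\alpha_t(x)>\beta_t(x)\}.
$$
We call $(\alpha,\beta)$ a {\it simple pair} if every site of $A_0$ is
to the left of every site of $B_0$. By Lemma \ref{paths} the same then
holds for $A_t$ and $B_t$ at all times. For a simple pair put
$m_t=\alpha_t\wedge\beta_t$. This need not be a trajectory, but it
dominates $\Phi_{0,t}m_0$. We define the {\it excess}
$$
E_t=\{x:(\Phi_{0,t}m_0)(x)<m_t(x)\}.
$$
A mark at $(x,t)$ is a {\it source} if $m_t(x)=1$, whereas the same
mark applied to $m_{t-}$ would leave a $0$ at $x$. Between sources
$m_t$ evolves as a trajectory, so that an empty excess remains empty. A
spontaneous mark is never a source.

We say that $x$ is a {\it contact site} at time $t$ if both $A_{t-}$
and $B_{t-}$ meet $\{x-1,x,x+1\}$. Sources occur only at contact sites,
since elsewhere $\alpha$ and $\beta$ are ordered on the three relevant
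sites. At any time there are at most two contact sites, so sources
occur at rate at most $4\Lambda$. There are none after $\alpha$ and
$\beta$ have become ordered.

A site {\it separates} at time $t$ if $A_t$ is strictly to its left and
$B_t$ strictly to its right. Just after a source, its site separates.
Consider a path which starts at a separating site and along which
$\alpha=\beta$. By Lemma \ref{paths} it separates at all times, and we
call it a {\it separating path}. If $\pi$ is a separating path on
$[s,t)$ and $x$ is a contact site at time $t$, then necessarily
\begin{equation}\label{squeeze}
\pi(t-)=x,\qquad x-1\in A_{t-},\qquad x+1\in B_{t-}.
\end{equation}

\begin{lemma}\label{reset}
If $x$ is a contact site at time $t$, then $E_{t-}\subset\{x\}$.
\end{lemma}

\begin{proof}
Trace a site of $E_{t-}$ backward within the excess, as in Lemma
\ref{paths}(b). This is possible at every mark which is not a source.
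Since $E_0=\emptyset$, we obtain a path which starts at a source. Along
it $\alpha=\beta=1$, so it is separating and (\ref{squeeze}) applies.
\end{proof}

Thus the whole excess descends from the last source. The next lemma
exploits the fact that this source could have been a spontaneous mark,
without any effect on the pair. Set
$\kappa=\epsilon/(\epsilon+2\Lambda)$.

\begin{lemma}\label{coin}
Let $(\alpha,\beta)$ be a simple pair. Suppose that the event $G$ is
either increasing or determined by the trajectories of $\alpha$ and
$\beta$. Then, for every $T$,
$$
P(G,\,E_T=\emptyset)\geq\kappa P(G).
$$
\end{lemma}

\begin{proof}
Call a mark at a contact site {\it active} if it is a source or a
spontaneous $+$ mark. An active mark at $x$ always results in
$\alpha(x)=\beta(x)=1$. If the last active mark in $(0,T]$ is
spontaneous, then $E_T=\emptyset$ by Lemma \ref{reset}. Hence, on
$\{E_T\neq\emptyset\}$, the last active mark exists and is a source.

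Suppose that $\omega\cup\{e\}\in G$ and that its last active mark is a
source $e$ at $(x,t)$. Let $e'$ be any spontaneous $+$ mark at $(x,t)$.
Replacing $e$ by $e'$ does not change the trajectories of $\alpha$ and
$\beta$, so $e'$ is the last active mark of $\omega\cup\{e'\}$.

If $G$ is determined by these trajectories, then
$\omega\cup\{e'\}\in G$. At given $(x,t)$ the marks $e$ have total
intensity at most $2\Lambda$, and the marks $e'$ have intensity
$\epsilon$. Applying Mecke's formula on both sides gives
\begin{equation}\label{mecke}
P(G,\,E_T\neq\emptyset)\leq\frac{2\Lambda}{\epsilon}
P(G,\hbox{ the last active mark is spontaneous}).
\end{equation}
The last probability is at most $P(G,\,E_T=\emptyset)$, which proves
the claim.

The same argument applies to an increasing $G$, since the replacement
raises all trajectories. Here, and in the one application of this case
below, an increasing event is understood to be defined in terms of
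trajectories and preserved when they are raised.
\end{proof}

Exchanging the two spin values preserves our assumptions. So everything
above has a dual version, with maxima in place of minima, concerning
$$
E^*_t=\{x:(\alpha_t\vee\beta_t)(x)<(\Phi_{0,t}(\alpha\vee\beta))(x)\}.
$$

Given an interval $I$, we write $(\xi,\xi',\xi'')$ for the
configuration equal to $\xi$ to the left of $I$, to $\xi'$ on $I$, and
to $\xi''$ to the right of $I$. The cell $C_t(I)$ is the set where
$(0,0,1)_t$ and $(0,1,1)_t$ differ. To replace the surrounding
half-lines by an arbitrary $\eta$ we use two simple pairs.

The {\it first pair} is $\alpha=(0,1,1)$, $\beta=(\eta,0,1)$, with
maximum $(\eta,1,1)$. The {\it second pair} is $\alpha=(\eta,0,1)$,
$\beta=(\eta,1,\eta)$, with minimum $(\eta,0,\eta)$. Consider the
events
$$
G^1_t=\{(0,1,1)_t\leq(\eta,0,1)_t\},\qquad
G^2_t=\{(\eta,1,\eta)_t\leq(\eta,0,1)_t\},
$$
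on which the respective pair is ordered from time $t$ on. With $E^*$
referring to the first pair and $E$ to the second, monotonicity gives
\begin{equation}\label{chain}
\begin{gathered}
\{C_t(I)=\emptyset\}\subset G^1_t,\qquad
G^1_t\cap\{E^*_t=\emptyset\}\subset G^2_t,\\
G^2_t\cap\{E_t=\emptyset\}\subset\{(\eta,0,\eta)_t=(\eta,1,\eta)_t\}.
\end{gathered}
\end{equation}

\begin{lemma}\label{damage}
For each $n$, as $t\to\infty$,
$$
S(n,t):=\sup_{\eta,\,|I|\leq n}P\big((\eta,0,\eta)_t\neq(\eta,1,\eta)_t\big)\to0.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{cells} choose $s$ with $g_s(n)\leq1/2$. Then
(\ref{chain}), Lemma \ref{coin} and its dual give
$S(n,s)\leq1-\kappa^2/2$. If $N$ is Poisson with mean $2\Lambda s$, the
Markov property at time $s$ yields
$$
S(n,s+t)\leq(1-\kappa^2/2)S(n+2R,t)+2P(N>R).
$$
Let $t\to\infty$ and then $R\to\infty$. We find that
$S_\infty=\sup_n\lim_tS(n,t)$ satisfies
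$S_\infty\leq(1-\kappa^2/2)S_\infty$, so it vanishes.
\end{proof}

\section{An old excess is unlikely}\label{s4}

By Lemma \ref{damage}, the excess created by a given source is unlikely
to last long. This is not enough for our purposes, because the number
of sources may be unbounded. We need the following uniform statement.

\begin{proposition}\label{old}
There is a function $\delta(r)\to0$, as $r\to\infty$, such that for
every simple pair and all $T\geq r$
$$
P\big(E_T\neq\emptyset,\hbox{ there is no source in }(T-r,T]\big)\leq\delta(r).
$$
The dual bound holds for $E^*_T$.
\end{proposition}

The proof depends on whether zeros can survive in the most hostile
surroundings, that is, on whether the following condition holds:
\begin{itemize}
\item[(Z)] for some interval $I$,\quad
$\inf_tP\big((1,0,1)\hbox{ has a $0$-path on }[0,t]\big)>0$.
\end{itemize}

\begin{lemma}\label{few}
If (Z) holds, the expected total number of sources is bounded uniformly
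over simple pairs.
\end{lemma}

\begin{proof}
By monotonicity and periodicity there are $n$ and $c_0>0$ such that,
for every $x$ and $I=[x-n,x+n]$, with probability at least $c_0$ the
trajectory of $(1,0,1)$ has a $0$-path on $[0,t]$ for every $t$.

Let a source occur at $(x,\sigma)$. With conditional probability
$(\epsilon e^{-2\Lambda})^{2n+1}$, each site of $I$ has exactly one
mark in $(\sigma,\sigma+1]$, a spontaneous $-$ mark. In this case the
constant path at $x$ is separating during that period. By
(\ref{squeeze}) only $x$ can be a contact site, so no source occurs.
At time $\sigma+1$ both $\alpha$ and $\beta$ vanish on $I$, and every
site of $I$ separates.

Let $\chi$ be the trajectory started from $(1,0,1)$ at time $\sigma+1$.
It dominates $\alpha$ and $\beta$, so its $0$-paths from that time are
separating. If there is a source at $(y,t)$ with $t>\sigma+1$, then by
(\ref{squeeze}) any such path is at $y$ just before $t$, and $\chi_t=1$
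at $y-1$, $y$ and $y+1$. So $\chi$ has no $0$-path on $[\sigma+1,t]$.

Consequently each source is the last one with conditional probability
at least $c_0(\epsilon e^{-2\Lambda})^{2n+1}$.
\end{proof}

When (Z) fails, Lemma \ref{damage} can be strengthened so as to allow
conditioning on events of arbitrarily small probability. An {\it upper
event} of $\eta$ is an event of the form
$\{(\eta_t)_{t\geq0}\in\Gamma\}$, where $\Gamma$ is measurable and
closed upward for the pointwise order. Let $\rho(n,t)$ be the least
constant such that
$$
P\big(H,\,(\eta,0,\eta)_t\neq\eta_t\big)\leq\rho(n,t)P(H)
$$
for all $\eta$, all $|I|\leq n$ and all upper events $H$ of $\eta$.

\begin{lemma}\label{ratio}
If (Z) fails, then $\rho(n,t)\to0$ as $t\to\infty$, for each $n$.
\end{lemma}

\begin{proof}
Choose $s$ such that, for all $|I|\leq n$, the increasing event
$$
Z=\{(1,0,1)\hbox{ has no $0$-path on }[0,s]\}
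$$
has probability at least $1/2$. On $Z$ we have $(1,0,1)_s=\one_s$, by
Lemma \ref{paths}(b). Harris' inequality gives $P(H\cap Z)\geq P(H)/2$.

Apply Lemma \ref{coin} to the event $H\cap Z$, which is preserved when
trajectories are raised, and to the pair $\alpha=(\eta,1,1)$,
$\beta=(1,0,1)$, whose minimum is $(\eta,0,1)$. On
$Z\cap\{E_s=\emptyset\}$ we have
$(\eta,0,1)_s=(\eta,1,1)_s\geq\eta_s$. Hence the event
$$
G=H\cap\{(\eta,0,1)_s\geq\eta_s\}
$$
has probability at least $\kappa P(H)/2$. This event is determined by
the trajectories of the simple pair $\alpha=(\eta,0,1)$, $\beta=\eta$,
whose minimum is $(\eta,0,\eta)$. A second application of Lemma
\ref{coin} gives
\begin{equation}\label{trial}
P\big(H,\,(\eta,0,\eta)_s=\eta_s\big)\geq\frac{\kappa^2}{2}P(H).
\end{equation}

Next we confine the discrepancies under the same conditioning. Call
$y\notin I$ a {\it barrier} if it has no $-$ mark in $(0,s]$, and
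during this period $\eta_t(y)$ either does not change or is changed by
a spontaneous mark. At a barrier the trajectories of $(\eta,0,\eta)$
and $\eta$ agree throughout $[0,s]$, so no discrepancy passes it.

Condition on the trajectory of $\eta$ and on all the $-$ marks. The
labels $u$ of the $+$ marks which change $\eta$ are then independent,
each uniform between $0$ and the corresponding flip rate. So the sites
outside $I$ without $-$ marks are barriers independently, with
probabilities at least $\epsilon/\Lambda$. Let $N$ be the number of
sites without $-$ marks in $(0,s]$ among the $R$ sites next to $I$ on a
given side. Since $N$ is increasing, Harris' inequality shows that
\begin{align*}
P(H,\hbox{ none of these $R$ sites is a barrier})
&\leq \mathbf{E}\big[1_H(1-\epsilon/\Lambda)^N\big]\\
&\leq P(H)\big(1-\epsilon e^{-\Lambda s}/\Lambda\big)^R.
\end{align*}

Given $\mathcal{F}_s$, the event $H$ is an upper event of $\eta_s$ for
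the dynamics after time $s$. Together with (\ref{trial}) this yields
$$
\rho(n,s+t)\leq(1-\kappa^2/2)\rho(n+2R,t)+2\big(1-\epsilon e^{-\Lambda s}/\Lambda\big)^R,
$$
and we conclude as in Lemma \ref{damage}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{old}]
Let $(x_j,\sigma_j)$ be the successive sources; the $\sigma_j$ are
stopping times. Let $\chi^j$ be the trajectory started from
$m_{\sigma_j}$ at time $\sigma_j$, and let $\tilde\chi^j$ be the one
started from the same configuration with a $0$ at $x_j$. By Lemma
\ref{reset}, $E_{\sigma_j}\subset\{x_j\}$. Considering the last source
before $T$, we see that the probability to be estimated is at most
\begin{equation}\label{sum}
\sum_jP\big(\sigma_j\leq T-r,\ \tilde\chi^j_T\neq\chi^j_T\big).
\end{equation}
If (Z) holds, this is at most a constant times $S(1,r)$, by the strong
Markov property and Lemma \ref{few}. Then Lemma \ref{damage} applies.

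Suppose that (Z) fails. Let $H_j$ be the event that $\sigma_j\leq T-r$
and $\chi^j$ has a $1$-path on $[\sigma_j,T]$ starting at $x_j$. By
Lemma \ref{paths}(b), $H_j$ contains the $j$-th event in (\ref{sum}).
Given $\mathcal{F}_{\sigma_j}$, it is an upper event of
$m_{\sigma_j}$. Therefore (\ref{sum}) is at most
$\rho(1,r)\sum_jP(H_j)$.

By Lemma \ref{ratio} it remains to check that the $H_j$ are disjoint.
Suppose that $H_j$ occurs and $\sigma_{j+1}\leq T$. On
$[\sigma_j,\sigma_{j+1})$ we have $\chi^j=m$, so the $1$-path is
separating. By (\ref{squeeze}), just before $\sigma_{j+1}$ it is at
$x_{j+1}$, and $\chi^j$ vanishes at both neighbours of this site. By
the definition of a source, $\chi^j$ vanishes also at $x_{j+1}$ at time
$\sigma_{j+1}$. So the path cannot continue, which is a contradiction.
Hence $H_j$ implies that the $j$-th source is the last one in $(0,T]$.

The dual bound follows by applying the result to the system with the
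spin values exchanged. We take for $\delta$ the larger of the two
bounds.
\end{proof}

\begin{corollary}\label{cor}
(a) For every $\eta$, every interval $I$ and all $s\geq 0$, $r>0$,
$$
P\big((\eta,0,\eta)_{s+2r}\neq(\eta,1,\eta)_{s+2r}\big)\leq P(C_s(I)\neq\emptyset)+2\delta(r).
$$
(b) There is a function $\Delta(R)\to0$, as $R\to\infty$, such that for
every simple pair and every $T$, each of $E_T$ and $E^*_T$ has diameter
larger than $R$ with probability at most $\Delta(R)$.
\end{corollary}

\begin{proof}
(a) We use (\ref{chain}). On $\{C_s(I)=\emptyset\}$ the first pair is
ordered from time $s$ on, so it has no later dual source. Outside an
event of probability at most $\delta(r)$ we then have
$E^*_{s+r}=\emptyset$, and $G^2_{s+r}$ occurs. On $G^2_{s+r}$ the
second pair has no source after $s+r$, so $E_{s+2r}=\emptyset$ outside
another event of probability at most $\delta(r)$.

(b) The excess lies in the region influenced by the last source. The
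expected number of sources in $(T-r,T]$ is at most $4\Lambda r$. Thus,
if $N$ is Poisson with mean $2\Lambda r$, the probability in question
is at most $\delta(r)+8\Lambda rP(N>R/2)$. Let $R\to\infty$ and then
$r\to\infty$.
\end{proof}

\section{Holes and the decay of cells}\label{s5}

We measure distances at time $t$ in units of
$$
w(t)=\max\{w\in p\mathbf{N}:g_t(800w)\leq1/800\}.
$$
By Lemma \ref{cells} this is well defined for large $t$ and tends to
infinity. We first show that $D_t$ has holes on this scale.

\begin{proposition}\label{holes}
For all large $t$, every interval of $w(t)$ sites meets $D_t$ with
probability at most $1-1/200$.
\end{proposition}

\begin{proof}
Write $w=w(t)$ and take $t$ so large that $\Delta(2w)\leq1/20$. If the
claim fails then, by periodicity, every interval of $2w$ sites meets
$D_t$ with probability larger than $1-1/200$.

Let $J$ be an interval made of nine blocks of $2w$ sites, and let
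$J^-,J^0,J^+$ be its three thirds, from left to right. The event $G$
that all the blocks meet $D_t$ has probability at least $1-9/200$. On
$G$, the intersection of $D_t$ with each third has diameter larger than
$2w$.

Let $M(k,J)$ be the event that $L^k_t$ takes both values on
$D_t\cap J$, and put $J_i=J+18wi$ for $0\leq i<40$. Since roots are
monotone, the events $M(k,J_i)$ are disjoint. By periodicity,
$$
P(M(k,J))=P(M(k+18wi,J_i))\leq P(M(k,J_i))+g_t(800w).
$$
Averaging over $i$ gives $P(M(k,J))\leq1/40+1/800$, for every $k$.

Let $U_k$ and $V_k$ be the parts of $G$ on which $L^k_t$ equals $1$,
respectively $0$, on all of $D_t\cap J$. As $k$ runs from $-\infty$ to
$\infty$, $P(U_k)$ decreases from $P(G)$ to $0$ in steps of at most
$g_t(1)\leq1/800$. Fix $k$ with $1/3\leq P(U_k)\leq1/3+1/800$. Since
$G\subset U_k\cup V_k\cup M(k,J)$, we have $P(V_k)\geq1/2$.

Now take the simple pair $\alpha=L^k$, $\beta=1-L^k$. Its minimum and
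maximum are $\zero$ and $\one$, so
$$
E_t=D_t\cap\{\alpha_t=\beta_t=1\},\qquad E^*_t=D_t\cap\{\alpha_t=\beta_t=0\}.
$$
Consider the increasing events
\begin{align*}
X&=\{\alpha\hbox{ has a $1$-path on $[0,t]$ ending in }J^-\},\\
Y&=\{\beta\hbox{ has a $1$-path on $[0,t]$ ending in }J^+\}.
\end{align*}
By Lemma \ref{paths}(b), $U_k\subset X$. On $V_k$, either $\beta_t=1$
somewhere in $D_t\cap J^+$, and then $Y$ occurs, or
$D_t\cap J^+\subset E^*_t$. Hence $P(Y)\geq1/2-1/20$, and Harris'
inequality gives
\begin{equation}\label{lower}
P(X\cap Y)\geq\frac13\cdot\frac9{20}=\frac{30}{200}.
\end{equation}

On the other hand, a site $z\in D_t$ with $\alpha_t(z)=0$ is the end of
a $0$-path of $\alpha$ from $(-\infty,k)$. This path stays to the left
of every $1$-path of $\alpha$ on $[0,t]$. So $\alpha_t=1$ on
$D_t\cap J^0$ when $X$ occurs. In the same way, $\beta_t=1$ on
$D_t\cap J^0$ when $Y$ occurs. Thus on $G\cap X\cap Y$ the diameter of
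$E_t$ exceeds $2w$, and
$$
P(X\cap Y)\leq\frac9{200}+\Delta(2w)\leq\frac{19}{200}.
$$
This contradicts (\ref{lower}).
\end{proof}

Because of the holes, a cell can be covered by long intervals whose
total length is, on average, less than that of the interval it came
from. Corollary \ref{cor}(a) allows us to start afresh from each of
them. Set $\theta=1/400$.

\begin{proposition}\label{contract}
For all large $t$, all integers $K\geq1$ and all $n\geq w(t)$,
\begin{equation}\label{decay}
g_{3Kt}(n)\leq\frac n{w(t)}\left((1-\theta)^K+\frac{2\delta(t)}\theta\right).
\end{equation}
\end{proposition}

\begin{proof}
Take $t$ so large that Proposition \ref{holes} applies and
$w=w(t)\geq800p$. For an interval $I=[a,b)$ with $|I|\geq w$, let
$\hat C=C_t(I)+\{0,\dots,w-1\}$. We claim that
\begin{equation}\label{cover}
\mathbf{E}|\hat C|\leq(1-\theta)|I|.
\end{equation}

Assign a site $y$ to $k$ if $D_t$ meets $(y-w,y]$ and the rightmost
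site of this intersection has root $k$. By Proposition \ref{holes} and
(\ref{mt}), the expected number of sites assigned to points of $I$ is
at most $(1-1/200)(|I|+p)$. If $y\in\hat C$ is not assigned to a point
of $I$ then, roots being monotone, $\max C_t(I)\in(y-w,y]$. There are
at most $w$ such sites. Therefore
$$
\mathbf{E}|\hat C|\leq(1-1/200)|I|+p+w\,g_t(|I|).
$$
We have $p\leq|I|/800$. Also $w\,g_t(|I|)\leq|I|/800$: this follows
from the definition of $w$ if $|I|\leq800w$, and from $g_t\leq1$
otherwise. This proves (\ref{cover}).

Now define
$$
q(s)=\sup_{n\geq w}\frac wn\,g_s(n)\leq1.
$$
Let $I_1,\dots,I_N$ be the maximal intervals of $\hat C$. Each has at
least $w$ sites, and $L^b_t=L^a_t$ outside their union. Pass from
$L^b_t$ to $L^a_t$ by changing the configuration on one $I_i$ at a
time. The two configurations involved in step $i$ lie between
$(\eta,0,\eta)$ and $(\eta,1,\eta)$, for the interval $I_i$ and an
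$\mathcal{F}_t$-measurable $\eta$. By the Markov property and Corollary
\ref{cor}(a) with $r=t$,
\begin{align*}
P(C_{s+3t}(I)\neq\emptyset\mid\mathcal{F}_t)
&\leq\sum_{i=1}^N\big(g_s(|I_i|)+2\delta(t)\big)\\
&\leq\big(q(s)+2\delta(t)\big)\frac{|\hat C|}w .
\end{align*}
Taking expectations and using (\ref{cover}), we get
$q(s+3t)\leq(1-\theta)(q(s)+2\delta(t))$. Iteration from $s=0$ gives
(\ref{decay}).
\end{proof}

\begin{corollary}\label{linear}
For every positive integer $M$, $\liminf_{T\to\infty}g_T(MT)=0$, where
$T$ runs over the integers.
\end{corollary}

\begin{proof}
Fix $K$ with $4800K(1-\theta)^K\leq1/1600$. For all large $t$,
(\ref{decay}) gives $g_{3Kt}(4800Kw(t))\leq1/800$, that is,
$$
w(3Kt)\geq6Kw(t).
$$
Hence $w(t_j)/t_j\to\infty$ along $t_j=(3K)^jt_0$, if $t_0$ is a large
integer. Now let $K'$ be any positive integer and put $T_j=3K't_j$. For
large $j$ we have $MT_j\leq w(t_j)$, so (\ref{decay}) gives
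$\limsup_jg_{T_j}(MT_j)\leq(1-\theta)^{K'}$. Since $K'$ is arbitrary,
the claim follows.
\end{proof}

\section{Exponential coalescence and its stability}\label{s6}

In this section we use the construction of Section \ref{s2} also for
rates which are not monotone. The {\it coalescence time} of the site
$x$ is
$$
\tau_x=\inf\{t\geq0:(\Phi_{-t,0}\eta)(x)\hbox{ does not depend on }\eta\}.
$$

\begin{theorem}\label{thm}
Let $c$ be periodic, strictly positive, nearest neighbour rates which
are attractive or repulsive, and let $\Lambda>\max c$. For each
$\ell\geq1$ there are $h,C,\gamma>0$ with the following property. For
all rates $c'$ of range $\ell$ with
$\sup_{x,\eta}|c'(x,\eta)-c(x,\eta)|\leq h$, and in particular for
$c'=c$,
\begin{equation}\label{tail}
P(\tau_x>t)\leq Ce^{-\gamma t},\qquad x\in\Z,\ t\geq0.
\end{equation}
The spin system with rates $c'$ has a unique invariant measure $\nu$,
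and (\ref{main}) holds.
\end{theorem}

\begin{proof}
Exchanging the spin values, and the signs of the marks, at the odd
sites turns repulsive rates into attractive periodic ones. It does not
affect the coalescence times. So we may assume that $c$ is attractive.

For any rates of range $\ell$ bounded by $\Lambda$, let $D_{s,t}$ be
the set of sites $z$ at which $(\Phi_{s,t}\eta)(z)$ depends on $\eta$.
For the rates $c$ we have $D_{0,t}=D_t$. With $v$ as in (\ref{cone})
and $t$ a positive integer, put
$$
Q(t)=\sup_{|J|=vt}P(D_{0,t}\cap J\neq\emptyset).
$$

Let $|J|=2vt$ and let $J'$ be $J$ enlarged by $vt$ sites on each side.
Outside an event of probability at most $2e^{-t}$, the spins in $J$ at
time $2t$ depend only on the spins in $J'$ at time $t$. In that case
$D_{0,2t}$ can meet $J$ only if $D_{t,2t}$ meets $J$ and $D_{0,t}$
meets $J'$. These two events are independent, so
$$
Q(2t)\leq8Q(t)^2+2e^{-t}.
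$$
Thus $y(t)=Q(t)+e^{-t/2}$ satisfies $y(2t)\leq8y(t)^2$. If
\begin{equation}\label{crit}
y(T)<1/16
\end{equation}
for some $T$, then $8y(2^jT)\leq2^{-2^j}$ for all $j\geq0$. Since
$P(\tau_x>t)\leq Q(t)$ and the left-hand side is monotone in $t$, this
gives (\ref{tail}), with constants depending only on $T$.

For the rates $c$, a root of a site of $D_T\cap J$ must influence that
site. Hence (\ref{cone}) gives $Q(T)\leq g_T(3vT)+2e^{-T}$. By
Corollary \ref{linear} we can fix $T$ such that
$$
g_T(3vT)+4e^{-T}+e^{-T/2}<1/32.
$$

Now run the rates $c'$ with the same marks, taking
$h<\Lambda-\max c$. Let $|J|=vT$ and let $J'$ be $J$ enlarged by $vT$
sites on each side. A mark acts in the same way for $c$ and $c'$ unless
its label is within $h$ of one of the finitely many values of $c$. For
small $h$, the probability that $J'\times(0,T]$ contains such a mark is
less than $1/32$. If there is none, and the backward influence region
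of $J$ stays in $J'$, then $D_{0,T}\cap J$ is the same for the two
systems. So (\ref{crit}) holds for $c'$, and (\ref{tail}) follows.

Finally, the limits $\xi_s=\lim_{t\to\infty}\Phi_{-t,s}\eta$ exist
almost surely and do not depend on $\eta$. They have a common law
$\nu$, which is invariant because $\xi_s=\Phi_{0,s}\xi_0$ and $\xi_0$
is independent of the marks after time $0$. For every $\eta$, the
configuration $\Phi_{-t,0}\eta$ has the law of $\eta_t$, and it agrees
with $\xi_0$ on $F$ when $\max_{x\in F}\tau_x<t$. This gives
(\ref{main}), hence also uniqueness.
\end{proof}

The proof shows that coupling from the past \cite{PW}, in the infinite
volume form of \cite{BS}, is efficient for these systems. By
(\ref{cone}) and (\ref{tail}), the spin $\xi_0(x)$ is determined by the
marks in a box around $(x,0)$ whose size has an exponential tail. In
particular $\nu$ has exponentially decaying correlations. To sample it
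exactly on $n$ sites, it suffices to go back for a time of mean
$O(\log n)$.

\begin{example}
Consider the contact process with spontaneous and cooperative births,
$$
\lambda_x(i,j)=b_0+b_1(i+j)+b_2ij,\qquad \mu_x(i,j)=1,
$$
where $b_0,b_1,b_2>0$. It is not additive, it is not reversible in
general, and the weak dependence criterion requires
$2(b_1+b_2)<1+b_0$. By Theorem \ref{thm} it is exponentially ergodic for
all values of the parameters. This includes arbitrarily small $b_0$
with $(b_1,b_2)$ critical for the process without spontaneous births.
\end{example}

We conclude with two remarks on the scope of the result. First, the
proof gives no explicit value of $\gamma$, since Proposition \ref{old}
is obtained without a rate. Second, periodicity is used in an essential
way through mass transport, and we do not know whether $\gamma$ can be
chosen to depend only on $\epsilon$ and $\Lambda$.

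\end{document}
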